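\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\Pro}{\mathcal{P}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\title{Hyperk\"ahler resolutions of quotients of tori and products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We classify the finite symplectic quotients of complex tori, and of products of compact K\"ahler symplectic manifolds, that are resolved by an irreducible holomorphic symplectic manifold. In every dimension the resolution is deformation equivalent to a Hilbert scheme of a K3 surface or to a generalized Kummer variety. So the Kummer construction yields no new hyperk\"ahler manifolds. The stabilizers are controlled by an integrality condition, which we get by moving traces on symplectic reflection algebras along quantized Procesi bundles. As an application we list the birational contractions of projective hyperk\"ahler manifolds that are not irreducible symplectic varieties.
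\end{abstract}
\maketitle

\section{Introduction}
This paper determines which hyperk\"ahler manifolds can be obtained by resolving a finite quotient of a torus or of a product.

We begin with the setting. An {\it IHS manifold} is a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of one symplectic form. Two infinite series of deformation types are known, both due to Beauville, \cite{Be1}. The Hilbert scheme $S^{[n]}$ of a K3 surface resolves $S^n/\Sy_n$. The generalized Kummer variety of a $2$-dimensional torus $A$ resolves $A_0^{n+1}/\Sy_{n+1}$, where $A_0^{n+1}\subset A^{n+1}$ is the kernel of the sum. It is an old question whether other finite groups, acting on other tori or products, lead to other IHS manifolds.

Fujiki studied such quotients in dimension $4$ under restrictions on the stabilizers, \cite{F}, and Menet continued this work for products of K3 surfaces, \cite{Me}. For tori, actions that fix the origin were examined by Andreatta and Wi\'sniewski, \cite{AW}, and by Kaplan and Schedler, \cite{KS}, mainly for complex reflection groups. A quotient of a torus by a group of order $32$ was resolved in \cite{DW}, and the resolution was identified in \cite{DGKKW}. Quotients coming from isotrivial Lagrangian fibrations with a section appear in \cite{KLM}. Our main result puts no restriction on the dimension, the group or the action.

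\begin{Thm}\label{Thm:main}
Let $M$ be a connected compact K\"ahler manifold of dimension $2n\geqslant 4$ with a holomorphic symplectic form, and suppose that $M$ is not an IHS manifold. Let a finite group $G$ act on $M$ preserving the form. Then $M/G$ has a resolution by an IHS manifold $X$ if and only if it is one of the following.
\begin{enumerate}
\item[(a)] $\Sym^n\Sigma$, where $\Sigma$ is a K3 surface with at worst Du Val singularities.
\item[(b)] $A_0^{n+1}/\Sy_{n+1}$, where $A$ is a $2$-dimensional torus.
\item[(c)] $(\Sym^2\Sigma)/F$, where $\Sigma$ is as in (a) and $F\cong(\Z/2)^4$ acts on $\Sigma$ faithfully and symplectically.
\end{enumerate}
The manifold $X$ is of $K3^{[n]}$ type in cases (a) and (c), and of generalized Kummer type in case (b).
\end{Thm}

Case (c) is Fujiki's example. We do not treat quotients of an IHS manifold $M$. For these see \cite{BGMM}.

The existence of $X$ forces the linear quotient $T_xM/G_x$ to have a projective symplectic resolution for each $x$. The published classification of such linear quotients leaves $45$ groups in dimension $4$ undecided, \cite[Section 6]{BST2}, and several of them act on tori. We get around this with the method of Losev, \cite{L1}. He quantizes a Procesi sheaf and twists it by line bundles, and so relates symplectic reflection algebras whose parameters differ by an integral vector. We use the resulting bimodules to transport traces. The outcome is Theorem \ref{Thm:integrality}: a certain sum over pairs of reflections is an intersection number on the resolution, and hence an integer.

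The rest of the proof is global. On the universal cover of a torus, fixed loci of reflections with independent normal directions always meet. So the possible stabilizers restrict the angles between all of these loci, and this leads either to (b) or to a product decomposition. Products are then handled by counting fixed points on K3 surfaces.

We give two applications. A normal projective variety with symplectic singularities is called {\it irreducible symplectic} if, on each of its quasi-\'etale covers, the symplectic form generates the algebra of reflexive forms. These varieties are the symplectic factors in the singular decomposition theorem, \cite{GGK,HP}.

\begin{Thm}\label{Thm:appl}
Let $X$ be a projective IHS manifold of dimension $2n\geqslant 4$.
\begin{enumerate}
\item If $X$ is birational to the quotient of an abelian variety by a finite group, then $X$ is of $K3^{[n]}$ type or of generalized Kummer type.
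\item Let $X\rightarrow Y$ be a birational morphism onto a normal projective variety. Then $Y$ is irreducible symplectic, or it is one of the varieties (a), (b), (c).
\end{enumerate}
\end{Thm}

\section{Preliminaries}
\subsection{Resolvable groups}
Let $(V,\omega)$ be a symplectic vector space of dimension $2n$ and let $\Gamma\subset\Sp(V)$ be finite. We call $\Gamma$ {\it resolvable} if $V/\Gamma$ has a projective symplectic resolution. A {\it reflection} is an element $s$ such that $V_s:=\operatorname{im}(s-1)$ has dimension $2$. The pointwise stabilizers of the subspaces $V^s$ are the {\it minimal parabolic subgroups}. They are finite subgroups of $\SL_2(\C)$, and each reflection lies in exactly one of them. We call $\Gamma$ {\it irreducible} if it preserves no proper nonzero symplectic subspace.

We will use the following known facts.

\begin{Prop}\label{Prop:known}
\begin{enumerate}
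\item A resolvable group is generated by reflections, \cite{V}.
\item If a neighborhood of $0$ in $V/\Gamma$ has a projective symplectic resolution, then $\Gamma$ is resolvable, \cite[Theorem 1.4]{K2}.
\item If $\Gamma$ is resolvable, then all $\Q$-factorial terminalizations of $V/\Gamma$ are smooth, \cite{N2}.
\item An irreducible resolvable group with $n\geqslant 3$ is either $\Sy_{n+1}$, acting on two copies of its reflection representation, or $K\wr\Sy_n$ with $1\neq K\subset\SL_2(\C)$, \cite{B1,BS,BST1,BST2}.
\item An irreducible resolvable group with $n=2$ that preserves a Lagrangian subspace is $\Sy_3$, $\Z/m\wr\Sy_2$ or the complex reflection group $G_4$, \cite{B1}.
\end{enumerate}
\end{Prop}

The next lemma is a device from \cite{BS}.

\begin{Lem}\label{Lem:partial}
Let $\Gamma$ be resolvable and permute the summands of an orthogonal decomposition $V=U_1\oplus U_2$ into symplectic planes. Let $H_i\subset \Gamma$ consist of the elements that act only on $U_i$, and let $S_i$ be the minimal resolution of $U_i/H_i$. Then all stabilizers of $\Gamma/(H_1\times H_2)$ on $S_1\times S_2$ are resolvable.
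\end{Lem}
\begin{proof}
The quotient of $S_1\times S_2$ is projective and crepant over $V/\Gamma$. So its $\Q$-factorial terminalization is also one of $V/\Gamma$. Apply (3) and (2) of Proposition \ref{Prop:known}.
\end{proof}

\subsection{Symplectic reflection algebras}
Let $\mathcal{S}\subset\Gamma$ be the set of reflections. For $s\in\mathcal{S}$ let $\pi_s$ be the projection onto $V_s$ along $V^s$, and put
$$\omega_s(u,v):=\omega(\pi_su,\pi_sv),\qquad \delta(s):=\det(1-s|_{V_s}).$$
A conjugation invariant function $c:\mathcal{S}\rightarrow\C$ defines the algebra $H_c$ of Etingof and Ginzburg, \cite{EG}. It is the quotient of $T(V)\#\Gamma$ by the relations
$$[u,v]=\omega(u,v)+\sum_{s\in\mathcal{S}}c(s)\omega_s(u,v)s,\qquad u,v\in V.$$
It is filtered, with associated graded algebra $R:=\C[V]\#\Gamma$. In particular it is Noetherian and has finite global dimension.

An element $g\in\Gamma$ is {\it elliptic} if $V^g=0$. A {\it trace} on an algebra is a linear function that vanishes on commutators. The algebra $H_0$ is the smash product of $\Gamma$ with the Weyl algebra. By \cite{AFLS}, every class function on $\Gamma$ supported on elliptic elements extends to a trace on $H_0$.

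\subsection{Quantized Procesi bundles}\label{SS_Procesi}
Let $Z\rightarrow V/\Gamma$ be a projective symplectic resolution. By \cite{BK}, it carries a Procesi bundle $\Pro$. This bundle has rank $|\Gamma|$, its endomorphism algebra is $R$, and $R\Hom(\Pro,\bullet)$ is a $\C[V]^\Gamma$-linear equivalence from $D^b(\operatorname{Coh}Z)$ to the bounded derived category of finitely generated right $R$-modules.

Each $\lambda\in H^2(Z,\C)$ defines a quantization of $Z$, and $\Pro$ deforms to a module $\Pro_\lambda$ over it. By \cite[Proposition 5.1]{L1}, there are an affine bijection $\lambda\mapsto c(\lambda)$ and filtered isomorphisms $\End(\Pro_\lambda)\cong H_{c(\lambda)}$ inducing the identity on $R$. For $L\in\Pic(Z)$, the sheaf $\mathcal{E}nd(\Pro)\otimes L$ deforms to a bimodule over $\mathcal{E}nd(\Pro_{\lambda+c_1(L)})$ and $\mathcal{E}nd(\Pro_\lambda)$, see the proof of \cite[Proposition 5.5]{L1}.

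Take the $\lambda$ with $c(\lambda)=0$ and set $c_L:=c(\lambda+c_1(L))$. The map $L\mapsto c_L$ is additive. We call $L$ {\it positive} if $\mathcal{E}nd(\Pro)\otimes L$ has no higher cohomology. For positive $L$, taking global sections gives a filtered $H_{c_L}$-$H_0$-bimodule $B_L$ with
\begin{equation}\label{eq:gr}
\gr B_L=\Hom(\Pro,\Pro\otimes L).
\end{equation}

We also need the explicit form of $c_L$. Let $K$ be a minimal parabolic subgroup. Over a slice to the corresponding stratum, $Z$ is the minimal resolution of $\C^2/K$. Its exceptional curves $C_N$ are indexed by the nontrivial irreducible representations $N$ of $K$. The map
\begin{equation}\label{eq:McKay}
L\mapsto\sum_N(L\cdot C_N)(\chi_N-\dim N)
\end{equation}
identifies the Picard group of this surface, which is a weight lattice, with the group of virtual characters of $K$ of degree $0$. The restriction of $c_L$ to $K$ is given by (\ref{eq:McKay}), up to a sign and a Weyl group element commuting with $N_\Gamma(K)$, both independent of $L$. See \cite[Section 3]{L2} and \cite[Sections 2.2, 2.3]{L1}.

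We say that a parameter is {\it integral} if it equals $c_L$ for some $L$.

\begin{Lem}\label{Lem:integral}
The following parameters are integral.
\begin{enumerate}
\item The function $\delta_{\mathcal{K}}$, where $\mathcal{K}$ is a conjugacy class of minimal parabolic subgroups. It equals $\delta$ on the members of $\mathcal{K}$ and $0$ on the other reflections.
\item The function $1-\varepsilon$, where $\varepsilon:\Gamma\rightarrow\{\pm1\}$ is a character.
\end{enumerate}
\end{Lem}
\begin{proof}
The map (\ref{eq:McKay}) sends $C_N$ to $-\delta\chi_N$, and these functions form a basis of the root lattice $Q_K$. The prime exceptional divisors of $Z$ over the stratum of $K$ cut out the sums of the $N_\Gamma(K)$-orbits of curves $C_N$, \cite{B2}. So an invariant function on $\mathcal{S}$ is integral as soon as its restriction to every $K$ lies in $Q_K$. This gives (1), because $\delta=-\sum_N(\dim N)\delta\chi_N$ on $K$.

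For (2), extend the line bundle defined by $\varepsilon$ on the smooth locus of $V/\Gamma$ to a line bundle $L$ on $Z$. On a slice, $L$ differs from the tautological bundle of $\varepsilon|_K$ by an exceptional divisor. So its class is $\varepsilon-1$ modulo $Q_K$. Twice this class lies in $Q_K$, and the Weyl group acts trivially modulo $Q_K$. Hence $c_L-(1-\varepsilon)$ restricts to an element of $Q_K$ for all $K$.
\end{proof}

\section{Integrality}
\subsection{Statement}
In this section $\dim V=4$, the group $\Gamma$ is irreducible and resolvable, and $Z$ is as in Section \ref{SS_Procesi}. For $s,s'\in\mathcal{S}$ set
$$\kappa(s,s'):=1-\tfrac12\tr(\pi_s\pi_{s'}).$$
Then\begin{equation}\label{eq:det}
\det(1-ss')=\delta(s)\delta(s')\kappa(s,s')^2.
\end{equation}
Indeed, $s^{-1}-s'=(s^{-1}-1)\pi_s+(1-s')\pi_{s'}$ factors through $V_s\oplus V_{s'}$. This shows that its determinant is $\delta(s)\delta(s')\det(1-\pi_s\pi_{s'}|_{V_s})$. The operator $\pi_s\pi_{s'}$ is self-adjoint on the symplectic plane $V_s$, so it is the scalar $1-\kappa(s,s')$.

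\begin{Thm}\label{Thm:integrality}
If $c$ is integral, then
$$f_c(g):=\sum_{s,s'\in\mathcal{S},\ ss'=g}c(s)c(s')\kappa(s,s')$$
is a virtual character of $\Gamma$.
\end{Thm}

\subsection{The Grothendieck group}
Put $\mathbf{K}:=K_0(Z)\otimes\C$. There is an isomorphism $\theta:\C\Gamma/[\C\Gamma,\C\Gamma]\rightarrow\mathbf{K}$ sending an idempotent $e$ to $[e\Pro]$. Let $\mathbf{K}^{ell}$ be the span of the $\theta(g)$ with $g$ elliptic.

A representation $\tau$ of $\Gamma$ is an $R$-module supported at $0$. Let $F_\tau$ be the corresponding complex on $Z$. It is supported on the central fiber, which has dimension at most $2$. The Euler pairing satisfies
\begin{equation}\label{eq:pairing}
\chi(\theta(a),F_\tau)=\chi_\tau(a),\qquad a\in\C\Gamma.
\end{equation}

\begin{Lem}\label{Lem:K}
A line bundle $L$ acts trivially on $\mathbf{K}^{ell}$, and $(L-1)^2\mathbf{K}\subset\mathbf{K}^{ell}$.
\end{Lem}
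\begin{proof}
Let $\mathbf{K}_c$ be the complexified Grothendieck group of sheaves supported on the central fiber. The classes $[F_\tau]$ with $\tau$ irreducible form a basis, so the Euler pairing between $\mathbf{K}$ and $\mathbf{K}_c$ is perfect. The character of $\sum_i(-1)^i\Lambda^iV$ is $\det(1-g)$. So the Koszul resolution shows that the natural map $\iota:\mathbf{K}_c\rightarrow\mathbf{K}$ has image $\mathbf{K}^{ell}$. Thus the rank of the form $\chi(\iota a,b)$ on $\mathbf{K}_c$ is the number $r$ of elliptic conjugacy classes.

By Riemann--Roch, this form is the intersection number of the $2$-dimensional support cycles of $a$ and $b$. The central fiber has $b_4(Z)=r$ components of dimension $2$, \cite{K1}. So the radical $\ker\iota$ of the form is spanned by the sheaves with support of dimension at most $1$.

It follows that $(L-1)\mathbf{K}_c\subset\ker\iota$, which is the first claim. It also follows that $(L^{-1}-1)^2$ kills $\ker\iota$. Hence $(L-1)^2\mathbf{K}$ lies in the annihilator of $\ker\iota$. This annihilator has dimension $r$ and contains $\mathbf{K}^{ell}$, so it equals $\mathbf{K}^{ell}$.
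\end{proof}

\subsection{Traces}
The following relation is of a familiar kind, compare \cite{KT}.

\begin{Lem}\label{Lem:trace}
Every trace $T$ on $H_c$ satisfies $T(1)=\frac12\sum_gf_c(g)T(g)$.
\end{Lem}
\begin{proof}
Let $x_1,y_1,x_2,y_2$ be a Darboux basis of $V$. Applying $T$ to $[x_1,y_1]+[x_2,y_2]$ gives $2T(1)+\sum_sc(s)T(s)=0$.

Now let $x,y$ be a Darboux basis of $V^s$. Both vectors commute with $s$, so $T([x,y]s)=0$. Since $\omega_{s'}(x,y)=\kappa(s,s')$, this reads $T(s)+\sum_{s'}c(s')\kappa(s,s')T(ss')=0$. Substitute it into the first relation.
\end{proof}

Next we move a trace along $B_L$. Traces were moved along Morita equivalences in a similar way in \cite{BEG}.

\begin{Lem}\label{Lem:transport}
Let $T$ be a trace on $H_0$, and define $t:\mathbf{K}\rightarrow\C$ by $t(\theta(a))=T(a)$. For positive $L$ there is a trace $T_L$ on $H_{c_L}$ such that $T_L(a)=t(L\cdot\theta(a))$ for all $a\in\C\Gamma$.
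\end{Lem}
\begin{proof}
By (\ref{eq:gr}), the right $H_0$-module $B_L$ is finitely generated, so it has a finite projective resolution. Each $h\in H_{c_L}$ is an endomorphism of this module, and therefore has a Hattori--Stallings trace in $H_0/[H_0,H_0]$. Let $T_L(h)$ be the value of $T$ on it. Then $T_L$ is a trace.

It is enough to check the formula for an idempotent $e\in\C\Gamma$. We have $\gr(eB_L)=R\Hom(\Pro,e\Pro\otimes L)$. Choose a finite graded resolution of this module by modules $U_i\otimes_{\C\Gamma}R$ with $U_i$ finite dimensional. It lifts to a resolution of $eB_L$ by the modules $U_i\otimes_{\C\Gamma}H_0$. Hence
$$T_L(e)=\sum_i(-1)^it([U_i\otimes_{\C\Gamma}\Pro])=t([e\Pro\otimes L]).\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{Thm:integrality}}
\begin{proof}
Fix $\tau$. Let $T$ be a trace on $H_0$ that equals $\chi_\tau$ on the elliptic elements and vanishes on the rest of $\Gamma$. By (\ref{eq:pairing}), $t$ agrees with $\chi(\bullet,F_\tau)$ on $\mathbf{K}^{ell}$.

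Let $N$ be a positive line bundle. By Lemmas \ref{Lem:K} and \ref{Lem:transport}, $T_N(g)=\chi_\tau(g)$ for elliptic $g$. By (\ref{eq:det}), the function $f_{c_N}$ is supported on elliptic elements. So Lemma \ref{Lem:trace} gives
\begin{equation}\label{eq:quadratic}
t(N\cdot[\Pro])=\tfrac12\sum_gf_{c_N}(g)\chi_\tau(g).
\end{equation}

Let $c=c_L$. Choose $N$ so ample that $N$, $N\otimes L$ and $N\otimes L^2$ are positive, and take the second difference of (\ref{eq:quadratic}). The right hand side is a quadratic form in $c_N$, so we get
$$\sum_gf_c(g)\chi_\tau(g)=t\big((L-1)^2N[\Pro]\big)=\chi\big((L-1)^2N[\Pro],F_\tau\big).$$
The second equality holds by Lemma \ref{Lem:K}. The last term is $\operatorname{rk}\Pro=|\Gamma|$ times the degree of $c_1(L)^2$ on the $2$-dimensional support cycle of $F_\tau$. So $|\Gamma|^{-1}\sum_gf_c(g)\chi_\tau(g)$ is an integer for every $\tau$.
\end{proof}

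Put $\nu(c):=\sum_sc(s)$. We have $\nu(\delta_{\mathcal{K}})=2\sum_{K\in\mathcal{K}}|K|$, and $\nu(1-\varepsilon)$ is twice the number of reflections with $\varepsilon(s)=-1$.

\begin{Cor}\label{Cor:div}
If $V$ is a simple $\C\Gamma$-module and $c$ is integral, then $2|\Gamma|$ divides $\nu(c)^2$.
\end{Cor}
\begin{proof}
By the Schur lemma, $\sum_sc(s)\pi_s$ is the scalar $\nu(c)/2$. So $\sum_gf_c(g)=\nu(c)^2/2$.
\end{proof}

\section{Stabilizers in dimension four}
Let $E_{32}$ denote the central product of the quaternion group $Q_8\subset\SL_2(\C)$ and the dihedral group of order $8$ in $\operatorname{O}_2(\C)$. It acts on $\C^2\otimes\C^2$. We call $\Gamma\subset\Sp_4(\C)$ {\it imprimitive} if it permutes the summands of an orthogonal decomposition into two symplectic planes.

\begin{Prop}\label{Prop:local}
Let $\Gamma\subset\Sp_4(\C)$ be irreducible and resolvable. Suppose that it is imprimitive, or that its character on $V$ is rational. Then $\Gamma$ is $K\wr\Sy_2$, $\Sy_3$, $G_4$ or $E_{32}$.
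\end{Prop}

By (5) of Proposition \ref{Prop:known}, we may assume in the proof that $V$ is a simple $\C\Gamma$-module.

\subsection{Imprimitive groups}
These groups were treated in \cite{BS,Y} using the tables of \cite{Co}. The tables have since been amended, \cite{T,W}, so we give an argument that avoids them.

Some reflection $\sigma\in\Gamma$ exchanges the two planes. Use it to identify them. The elements of $\Gamma$ then have the form $(k,k')$ or $(k,k')\sigma$. Let $K\subset\SL_2(\C)$ be the group of the entries that occur, and let $H:=\{h\mid(h,1)\in\Gamma\}$. The coset $k'H$ is the image of $kH$ under an automorphism $\alpha$ of $K/H$, and $|\Gamma|=2|K||H|$.

The reflections exchanging the planes are the elements $(y,y^{-1})\sigma$ of $\Gamma$. Let $\Phi\subset K$ be the set of such $y$. It contains $H$, and it generates $K$ because $\Gamma$ is generated by reflections. The automorphism $\alpha$ inverts the images of the elements of $\Phi$. The group $K$ is not cyclic, since $V$ is simple.

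{\it Case 1: $H\neq 1$}. For $\mathcal{K}=\{H\times1,1\times H\}$ we have $\nu(\delta_{\mathcal{K}})=4|H|$. By Corollary \ref{Cor:div}, $[K:H]$ divides $4$. If $K=H$, then $\Gamma=K\wr\Sy_2$. If $[K:H]=2$, the character $\varepsilon((k,k')\sigma^i)=kH\in\{\pm1\}$ has $\nu(1-\varepsilon)=2|H|$. Since $2|\Gamma|=8|H|^2$, this contradicts Corollary \ref{Cor:div}.

Let $[K:H]=4$. Then $K$ is binary dihedral of order $4m$, the group $H$ is generated by $a^2$ with $a$ of order $2m$, and $\alpha$ is the inversion. For $m=2$ we get $E_{32}$. Let $m\geqslant3$. The minimal resolution of $\C^2/H$ is toric and has a chain of $m$ torus fixed points. The element $a$ fixes these points, and every element of $K$ preserves or reverses the chain. So the first two points $x,x'$ lie in different $K$-orbits. The stabilizer of $(x,x')$ in $\Gamma/(H\times H)$ contains $(a,a)$ but no reflection. This contradicts Lemma \ref{Lem:partial}.

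{\it Case 2: $H=1$}. View $K$ as a group of unit quaternions. It contains $-1$, and $\alpha(-1)=-1$, so $-1\in\Gamma$. Let $\Gamma$ act on $\HH$ by $(k,k')x=kxk'^{-1}$ and $\sigma x=-\bar{x}$. The kernel is $\{\pm1\}$, and $(y,y^{-1})\sigma$ acts as the orthogonal reflection with root $y$. So $W:=\Gamma/\{\pm1\}$ is a real reflection group whose set of unit roots is $\Phi$.

Suppose that a unit vector $u$ is orthogonal to $\Phi$. It is imaginary, since $1\in\Phi$, and conjugation by $u$ inverts every element of $\Phi$. Then $\alpha$ is conjugation by $u$. So the two planes are isomorphic $K$-modules, and $V$ is not simple. Hence $W$ has rank $4$.

Since $H=1$, the group $W$ contains no left multiplication other than $1$. In particular $-1\notin W$. So $W$ has type $A_4$, or has a factor $A_1$, or has type $I_2(a)\times I_2(b)$ with $a,b\geqslant 3$.

The sign character of a direct factor of $W$ with $N$ reflections has $\nu(1-\varepsilon)=4N$. So $|W|$ divides $4N^2$. This fails for $A_4$ and for a factor $A_1$. In the last case it forces $a=b$. But $I_2(a)\times I_2(a)$ contains a left multiplication of order $a$. So Case 2 does not occur.

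\subsection{Primitive groups}
Now let $\Gamma$ be primitive with rational character. By \cite[Theorems 3.6 and 4.2]{Co}, it falls under one of the three cases below, and we exclude each of them. For the data on the groups $W(O_i)$ and $W(P_i)$ see \cite[Table III]{Co} and \cite[Section 5]{RS}.

{\it Case 1}. We have $V=\h\oplus\h^*$ and $\Gamma=\Gamma'\sqcup\Gamma'\sigma$. The group $\Gamma'\subset\operatorname{GL}(\h)$ is primitive, so its image in $\operatorname{PGL}(\h)$ has order $m\geqslant12$. The reflection $\sigma$ exchanges $\h$ and $\h^*$, and $\sigma g\sigma=g/\det g$.

Let $d$ be the number of scalars in $\Gamma'$. A scalar $z$ has trace $2(z+z^{-1})$ on $V$, so $d\leqslant6$. An element $g\sigma$ has trace $0$, so it is a reflection exactly when it is an involution. This means $g^2=\det g$, that is, $g$ is a scalar. So the character $\varepsilon$ with kernel $\Gamma'$ has $\nu(1-\varepsilon)=2d$. But $2|\Gamma|=4dm$ does not divide $4d^2$.

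{\it Case 2: $\Gamma=W(P_i)$, $i=1,2,3$}. The orders are $320$, $1920$ and $3840$. For $i=2,3$ there is a class $\mathcal{K}$ of ten minimal parabolic subgroups isomorphic to $Q_8$. Then $\nu(\delta_{\mathcal{K}})=160$ is prime to $3$, while $|\Gamma|$ is not.

For $i=1$ there are ten minimal parabolic subgroups, all conjugate and cyclic of order $4$. The group $\Gamma$ is solvable and is generated by them. So it has a character $\varepsilon$ of order $2$, which is nontrivial on each of them. Then $\nu(1-\varepsilon)=40$, and $640$ does not divide $1600$.

{\it Case 3: $\Gamma=W(O_i)$, $i=1,2,3$}. The minimal parabolic subgroups have order $2$ or $3$. The reflections of order $3$ generate a subgroup $\Gamma'\ni-1$ such that $\Gamma'/\{\pm1\}$ is the alternating group of degree $5$ or $6$, and they form one conjugacy class in $\Gamma'$. After an outer automorphism, if needed, they map bijectively onto the $3$-cycles. The function $c$ equal to $\delta=3$ on them and to $0$ on the other reflections is integral.

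A $5$-cycle is a product of two $3$-cycles in exactly five ways, and conjugation by the $5$-cycle permutes these factorizations transitively. So the five corresponding products of reflections are all equal to one element $g$. Thus $f_c(-g)=0$ and, by (\ref{eq:det}), $f_c(g)^2=225\det(1-g)$.

One of $\pm g$ has order $5$. It is not a reflection, so its eigenvalues are primitive fifth roots of unity. Hence $\det(1-g)$ divides $5^4$ in the ring of algebraic integers, and $2$ does not divide $f_c(g)$. But $2$ divides $f(g)-f(-g)$ for every virtual character $f$. This contradicts Theorem \ref{Thm:integrality} and completes the proof of Proposition \ref{Prop:local}.

\section{Classification of the quotients}
\subsection{Passing to the universal cover}\label{SS_reduction}
Let $M,G$ be as in Theorem \ref{Thm:main}, with $G$ acting faithfully, and let $X\rightarrow M/G$ be a resolution by an IHS manifold. Write $M/G=\tilde{M}/\Pi$, where $\tilde{M}$ is the universal cover and $\Pi$ is the group of all lifts of elements of $G$. An element of $\Pi$ is called a reflection if its fixed locus has a component of codimension $2$. Such a component is a {\it mirror}. The {\it order} of a mirror is the order of its pointwise stabilizer.

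\begin{Lem}\label{Lem:reduction}
\begin{enumerate}
\item All stabilizers of $\Pi$ are resolvable.
\item $\Pi$ is generated by reflections.
\item Either $\tilde{M}=S^n$ for a K3 surface $S$ and $\Pi$ permutes the factors transitively, or $\tilde{M}=V$ is a vector space and $\Pi$ is a crystallographic group with irreducible linear part.
\end{enumerate}
\end{Lem}
\begin{proof}
Since $M/G$ has quotient singularities, $H^2(X,\Q)$ is spanned by $H^2(M/G,\Q)$ and the exceptional divisors. We can perturb a K\"ahler class so that its exceptional part is rational. That part is then relatively ample. So the resolution is projective, and (1) follows from (2) of Proposition \ref{Prop:known}.

The space $M/G$ is simply connected because $X$ is. So $\Pi$ is generated by the stabilizers of points, \cite{Ar}, and (2) follows from (1).

By \cite{Be1,Be2}, $\tilde{M}$ is the product of a vector space and of IHS manifolds, and $\Pi$ respects this decomposition. Each orbit of factors contributes an invariant $2$-form, and invariant forms extend to $X$. So there is only one orbit. In the flat case, the linear part is irreducible for the same reason.

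In the other case $\tilde{M}=S^k$ for an IHS manifold $S$. If $k=1$, then $\chi(\mathcal{O}_M)=n+1=\chi(\mathcal{O}_S)$ and $M=S$, which is excluded. So some reflection moves a factor. Its fixed locus has codimension at least $\dim S$, hence $\dim S=2$.
\end{proof}

We say that $\Pi$ has {\it product type} if $\tilde{M}=\Omega^n$, the group $\Pi$ permutes the factors transitively, and one of the following holds:
\begin{itemize}
\item $\Omega$ is a K3 surface,
\item $\Omega=\C^2$ and some reflection in $\Pi$ acts on one factor only.
\end{itemize}

\subsection{The flat case}
\begin{Prop}\label{Prop:flat}
Suppose $\tilde{M}=V$. Then $\Pi$ has product type, or $M/G$ is as in (b).
\end{Prop}

Let $\Gamma$ be the linear part of $\Pi$ and let $\Lambda\subset\Pi$ be the lattice of translations. The group $\Gamma$ preserves $\Lambda$, so its character is rational. Embedding $\Gamma$ into a maximal compact subgroup of $\Sp(V)$, we view $V$ as a quaternionic Hermitian space. The normal direction of a mirror is a quaternionic line, which we call a {\it root line}. Mirrors with linearly independent root lines have a common point.

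\begin{Lem}\label{Lem:Kummer}
Suppose that $\Gamma=\Sy_{n+1}$ is the stabilizer of a point of $V$. Then $M/G$ is as in (b).
\end{Lem}
\begin{proof}
Take this point as the origin, and write $V=\{z\in\HH^{n+1}\mid\sum z_i=0\}$. Let $\Lambda'\subset\Lambda$ be generated by the intersections of $\Lambda$ with the root lines. Then $\Lambda'=V\cap\Lambda_0^{n+1}$ for a lattice $\Lambda_0\subset\HH$. We have to show that $\Lambda'=\Lambda$.

Let $w$ be an $(n+1)$-cycle and put $P:=(1-w)^{-1}\Lambda$. The linear part of the stabilizer of a point of $P$ contains $w$ and is generated by transpositions. So it is all of $\Gamma$. Hence $P$ is $\Gamma$-stable, and $(1-s)P\subset\Lambda'$ for every transposition $s$. So $\Gamma$ acts trivially on $P/\Lambda'$, and $\Lambda=(1-w)P\subset\Lambda'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:flat} for $n\geqslant3$]
Call a family of mirrors {\it admissible} if its root lines are linearly independent and their non-orthogonality graph is connected. Since $\Gamma$ is irreducible and is generated by the linear parts of reflections of $\Pi$, every admissible family extends to one with $n$ members. These meet at a point with irreducible stabilizer. By (4) of Proposition \ref{Prop:known}, there are two cases.

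{\it Case 1: some point has stabilizer $K\wr\Sy_n$ with $K\neq1$}. Take it as the origin, and let $V=\HH^n$ be the corresponding decomposition. Consider a mirror whose root line is not a coordinate line, and let $v$ be a unit vector on this line.

If $v_j\neq0$, the mirror meets the $j$th coordinate line at a point $y$. The stabilizer $\Pi_y$ is irreducible, and the pointwise stabilizer of the $j$th line in it is $K\wr\Sy_{n-1}$. The latter has two root lines at an angle of $45^\circ$, which does not happen in a symmetric group. So $\Pi_y$ is a wreath product, and the $j$th line is one of its coordinate lines. It follows that $|v_j|^2=1/2$ and that the mirror has order $2$.

Thus $v$ has exactly two nonzero coordinates, and the reflection in the mirror exchanges the two corresponding factors. So $\Pi$ has product type.

{\it Case 2: all irreducible stabilizers are $\Sy_{n+1}$}. Then all mirrors have order $2$, and the root lines of an admissible family lie in a root system of type $A_n$. Take a point with stabilizer $\Sy_{n+1}$ as the origin, so that the lines spanned by the vectors $e_i-e_j\in\HH^{n+1}$ are root lines.

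Suppose that there is another root line, spanned by $v$ with $|v|^2=2$. Then $|v_i-v_j|\in\{0,1\}$ for all $i,j$. If $v_i,v_j,v_k$ are distinct, the projection of $v$ to the span of $e_i-e_j$ and $e_j-e_k$ has squared length $1$. So $v,e_i-e_j,e_j-e_k$ come from an admissible family. But in type $A$, a root outside a subsystem $A_2$ is orthogonal to some root of this subsystem, and $v$ is not.

Hence the $v_i$ take two values, say with multiplicities $a$ and $b$. From $ab/(a+b)=|v|^2=2$ we get $a,b\geqslant3$. We may assume that $v_1=v_2\neq v_3=v_4$. Then the vectors $v,e_1-e_2,e_2-e_3,e_3-e_4$ form a diagram $D_4$, which is impossible in type $A$. So there are no other root lines, $\Gamma=\Sy_{n+1}$, and Lemma \ref{Lem:Kummer} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:flat} for $n=2$]
If $\pi$ is the projection onto the root line of a mirror, we call $a:=2\pi-1$ the {\it axis} of the mirror. It is a unit vector in the space of traceless quaternionic Hermitian operators, with the scalar product $(a,b)=\frac14\tr(ab)$. Orthogonal root lines have opposite axes. A reflection of order $2$ with axis $a$ has linear part $-a$, so it acts by $-1$ on $a^\perp$.

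Two mirrors with different axes $a,b$ meet at a point. By Proposition \ref{Prop:local}, its stabilizer is in the following list.
\begin{itemize}
\item $K_1\times K_2$. Here $(a,b)=-1$.
\item $\Sy_3$. There are three mirrors, of order $2$, and $(a,b)=-1/2$.
\item $G_4$. There are four mirrors, of order $3$, and $(a,b)=-1/3$.
\item $E_{32}$ or $\Z/2\wr\Sy_2$. The mirrors have order $2$, and $(a,b)\in\{0,-1\}$.
\item $K\wr\Sy_2$ with $|K|>2$. Two mirrors have order $|K|$ and opposite axes. The others have order $2$, and their axes are orthogonal to these two.
\end{itemize}

Suppose that $G_4$ occurs, with axes $a_1,\ldots,a_4$. Their sum is zero. By the list, any other axis $b$ satisfies $(b,a_i)\leqslant0$ for all $i$. So it is orthogonal to all $a_i$, and its mirror has order $2$. The reflection in this mirror produces the axis $-a_1$. This is impossible, since $(-a_1,a_2)>0$. So there are only four axes.

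A reflection with axis $a_1$ permutes $a_2,a_3,a_4$, and its linear part is determined by the image of $a_2$. Hence $\Gamma=G_4$. The element $-1$ has $256$ fixed points on $V/\Lambda$. The stabilizer of each of them is generated by reflections and contains $-1$, so it is $G_4$. But an element of order $4$ has only $16$ fixed points. So $G_4$ does not occur, compare \cite{AW,KS}.

If some mirror with axis $a$ has order greater than $2$, then by the list
\begin{itemize}
\item[($*$)] every mirror has axis $\pm a$, or has order $2$ and axis orthogonal to $a$.
\end{itemize}
Under condition ($*$), the group $\Gamma$ permutes the two root lines with axes $\pm a$, so $\Pi$ has product type.

It remains to consider the case when all mirrors have order $2$. Then different axes have nonpositive scalar product. If $\Sy_3$ does not occur, every axis satisfies ($*$). If it occurs, its three axes add up to zero, and the argument above shows that there are no other axes. Then $\Gamma=\Sy_3$ and Lemma \ref{Lem:Kummer} applies.
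\end{proof}

\subsection{Products of at least three surfaces}
We recall from \cite{Ni} that a nontrivial symplectic automorphism of finite order of a K3 surface has a finite nonempty fixed set. It has $8$, $6$ and $4$ points for the orders $2$, $3$ and $4$, respectively.

\begin{Prop}\label{Prop:prod3}
Let $\Pi$ have product type and $n\geqslant3$. Then $\Pi=\Delta\wr\Sy_n$ for a group $\Delta$ acting on $\Omega$, and $M/G$ is as in (a).
\end{Prop}
\begin{proof}
{\it Step 1}. A reflection either acts on one factor only, or acts on two factors by $(x_i,x_j)\mapsto(\gamma x_j,\gamma^{-1}x_i)$. Using $n-1$ reflections of the second kind, identify the factors so that $\Sy_n\subset\Pi$. Put
$$\Delta:=\{\gamma\mid(\gamma,\gamma^{-1},1,\ldots,1)\in\Pi\},\qquad H:=\{\gamma\mid(\gamma,1,\ldots,1)\in\Pi\}.$$
Conjugating a reflection in the factors $1,2$ by one in the factors $2,3$, we see that $\Delta$ is a group. It contains $H$. The commutator of $(\gamma,\gamma^{-1},1)$ and $(\beta,1,\beta^{-1})$ shows that $H\supset[\Delta,\Delta]$. Therefore
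$$\Pi=\{(\gamma_1,\ldots,\gamma_n)w\in\Delta\wr\Sy_n\mid\gamma_1\cdots\gamma_n\in H\}.$$

Every coset of $H$ in $\Delta$ contains an element with a fixed point. For a K3 surface this is clear. For $\Omega=\C^2$, the group $H$ contains an element with nontrivial linear part. Hence so does every coset, and such an element has a fixed point. In both cases $\Omega/\Delta$ is a K3 surface with at worst Du Val singularities. It remains to prove that $H=\Delta$.

{\it Step 2}. Call $p\in\Omega$ {\it bad} if $\Delta_p\not\subset H$. Let $p$ be bad, and let $\Gamma$ be the stabilizer of $(p,\ldots,p)$. It is irreducible.

The reflections of $\Gamma$ that exchange two factors are all conjugate, and their planes $V_s$ are not pairwise orthogonal. So, if $\Gamma$ were a wreath product, its coordinate planes would be the tangent planes of the factors. This would give $H_p=\Delta_p$. Hence $\Gamma\cong\Sy_{n+1}$, by (4) of Proposition \ref{Prop:known}. Since $\Gamma$ surjects onto $\Sy_n$, we have $n=3$. From $24=6|\Delta_p|^2|H_p|$ we get $|\Delta_p|=2$ and $H_p=1$.

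{\it Step 3}. Suppose that $H\neq\Delta$. For a bad point $p$, let $t_p\in\Delta/H$ be the image of the generator of $\Delta_p$. It depends only on the orbit of $p$. By Step 1, every nontrivial element of $\Delta/H$ is some $t_p$. So $n=3$ and $\Delta/H$ is an elementary abelian $2$-group.

If $|\Delta/H|\geqslant4$, choose bad points $p,q,r$ such that $t_p,t_q,t_r$ are distinct and have product $1$. The stabilizer of $(p,q,r)$ is $\{\pm1\}$, which is not generated by reflections.

If $|\Delta/H|=2$, this group has eight fixed points on the minimal resolution of $\Omega/H$, which is a K3 surface. They lie over images of bad points, and these images are smooth points of $\Omega/H$. So there are bad points $p,q$ in different $\Delta$-orbits. For generic $r$, the stabilizer of $(p,q,r)$ is generated by $(-1,-1,1)$ and again contains no reflection.
\end{proof}

\subsection{Products of two surfaces}
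The fixed point analysis below continues that of \cite{F,Me}.

\begin{Prop}\label{Prop:prod2}
Let $\Pi$ have product type and $n=2$. Then $M/G$ is as in (a) or (c).
\end{Prop}
\begin{proof}
{\it Step 1}. Identify the factors using a reflection $\sigma$ that exchanges them. Put $H:=\{\gamma\mid(\gamma,1)\in\Pi\}$. If $\Omega=\C^2$, then $H$ contains an element with nontrivial linear part, and its commutators with $\Lambda$ form a lattice in $\Omega$. So in both cases $\Sigma:=\Omega/H$ is a K3 surface with at worst Du Val singularities. Let $S$ be its minimal resolution.

The finite group $\bar{\Pi}:=\Pi/(H\times H)$ acts on $S\times S$. It consists of the elements $(f,\alpha(f))$ and $(f,\alpha(f))\sigma$. Here $f$ runs over a group $F$ acting faithfully and symplectically on $S$, and $\alpha\in\operatorname{Aut}(F)$. All reflections of $\bar{\Pi}$ exchange the factors and have order $2$. They generate $\bar{\Pi}$, so $F$ is generated by elements inverted by $\alpha$.

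It is enough to show that $F$ is trivial or isomorphic to $(\Z/2)^4$. Indeed, then $\alpha=\operatorname{id}$ and $M/G=(\Sym^2\Sigma)/F$.

{\it Step 2}. Let $1\neq f\in F$, $x\in S^f$ and $y\in S^{\alpha(f)}$. By Lemma \ref{Lem:partial}, the stabilizer of $(x,y)$ is resolvable. It is nontrivial, so it contains a reflection, and $y\in Fx$. Hence $S^f$ lies in one $F$-orbit.

By Proposition \ref{Prop:local}, the stabilizer is $(\Z/2)^2$, $\Sy_3$, $\Z/2\wr\Sy_2$ or $E_{32}$. Its subgroup preserving the factors has index $2$ and embeds into $\SL_2(\C)$. This excludes $E_{32}$, because $\SL_2(\C)$ has no subgroup of order $16$ and exponent $4$. So this subgroup has order at most $4$. In particular, all elements of $F$ have order at most $4$, and each $F_x$ is cyclic or isomorphic to $Q_8$.

Any subgroup $Q_8\subset F$ has a fixed point. Indeed, each of its three cyclic subgroups of order $4$ fixes four of the eight fixed points of the center. So if $F_x\cong Q_8$, we can take $y$ fixed by $\alpha(F_x)$, which contradicts the previous paragraph. Thus every $F_x$ is cyclic of order at most $4$.

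It follows that, for $f$ of prime order, the normalizer of $\langle f\rangle$ is transitive on $S^f$. Therefore:
\begin{itemize}
\item a subgroup of order $3$ has normalizer of order $18$,
\item an involution that is not a square has centralizer of order $16$,
\item an involution that is a square has centralizer of order $32$. It lies in $8/4=2$ cyclic subgroups of order $4$, so it has exactly four square roots.
\end{itemize}

{\it Step 3}. Suppose that $3$ divides $|F|$. Then $|F|$ is even. Applying Step 2 to central elements of Sylow subgroups, we get $|F|=144$ or $288$. There are no elements of order $6$, so the conjugacy class of a nontrivial $2$-element has size divisible by $9$. Let $k\leqslant4$ be the number of conjugacy classes of subgroups of order $3$. Each of them accounts for $|F|/9$ elements, so $1+k|F|/9\equiv0\pmod 9$. This gives $k\equiv5$ or $k\equiv7\pmod 9$, a contradiction.

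So $F$ is a $2$-group. If it is nontrivial, its order is $16$ or $32$. If $|F|=16$, then no involution is a square, and $F\cong(\Z/2)^4$.

{\it Step 4}. Suppose that $|F|=32$. By Step 2, the set of squares is the group $C$ of central elements of order at most $2$. Squaring defines a quadratic map $q:F/C\rightarrow C$ of vector spaces over $\mathbb{F}_2$, whose polarization is the commutator. Each nonzero value is taken $4/|C|$ times.

If $|C|=2$, then $q$ is nonzero at exactly two points of $\mathbb{F}_2^4$. But a nonzero quadratic form on this space is nonzero at four or more points.

So $|C|=4$, and $q$ is nonzero at exactly three points $a,b,c\in\mathbb{F}_2^3$, where it takes distinct values. Choose a nonzero vector $u\notin\{a,b,c,a+b,a+c,b+c\}$. It is the class of an involution. Its commutators with $a,b,c$ are $q(a),q(b),q(c)$, so its centralizer has order $8$. This contradicts Step 2.
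\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}
\begin{proof}
If $X$ exists, then $M/G$ is in the list, by Lemma \ref{Lem:reduction} and Propositions \ref{Prop:flat}, \ref{Prop:prod3}, \ref{Prop:prod2}.

Conversely, let $S$ be the minimal resolution of $\Sigma$. The space (a) is resolved by $S^{[n]}$, and (b) by a generalized Kummer variety. In case (c), the quotient $S^{[2]}/F$ has a resolution by an IHS manifold of $K3^{[2]}$ type, see \cite{F} and \cite{BGMM}. Any other IHS resolution is bimeromorphic to the one just named, and so is deformation equivalent to it, \cite{Hu}.
\end{proof}

\section{Applications}
We now prove Theorem \ref{Thm:appl}.

\subsection{Birational quotients}\label{SS_birat}
Let $M$ be a projective manifold with trivial canonical bundle, and suppose that $M/G$ is birational to a projective IHS manifold $X$. The form on $X$ pulls back to a $G$-invariant $2$-form on $M$. Its top power is a nonzero section of the trivial bundle, so it is symplectic.

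A $\Q$-factorial terminalization of $M/G$ is a symplectic variety birational to $X$. By \cite{N1} and \cite[Theorem 6.16]{BL}, it is a locally trivial deformation of $X$. So it is an IHS manifold of the same deformation type. If $M$ is not an IHS manifold, Theorem \ref{Thm:main} applies. In particular, we get (1) of Theorem \ref{Thm:appl}.

\subsection{Contractions}
\begin{proof}[Proof of (2) of Theorem \ref{Thm:appl}]
By \cite{GGK,HP}, the variety $Y$ has a quasi-\'etale cover $B\times\prod_iY_i$, where $B$ is an abelian variety and the $Y_i$ are irreducible symplectic. The algebraic fundamental groups of the $Y_i^{reg}$ are finite, \cite[Section 13]{GGK}, so we may assume that they are trivial. The Galois closure of the cover then has the same form. So we may assume that the cover is Galois, with group $G$.

The factors $Y_i$ correspond to the nontrivial indecomposable summands of the tangent sheaf, and there are no nonzero maps between summands coming from different factors. So $G$ respects the decomposition. As in Lemma \ref{Lem:reduction}, it has only one orbit of factors. If the cover is $B$, then Theorem \ref{Thm:main} applies. If the cover is $Y_1$, then $Y$ is irreducible symplectic.

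Let the cover be $Y_1^k$ with $k\geqslant2$. Since $X$ is simply connected, $G$ is generated by the inertia groups over the exceptional divisors of $X\rightarrow Y$. This morphism is semismall, \cite{K3}, so these divisors map onto subvarieties of codimension $2$. Hence $G$ is generated by elements whose fixed locus has codimension $2$. One of them moves a factor, so $Y_1$ is a surface.

The minimal resolution $S$ of $Y_1$ is a K3 surface, and $S^n/G$ is birational to $X$. By Section \ref{SS_birat}, the group $G$ is as described in the proofs of Propositions \ref{Prop:prod3} and \ref{Prop:prod2}. So $Y=Y_1^n/G$ is $\Sym^n(Y_1/H)$ or $(\Sym^2(Y_1/H))/F$ with $F\cong(\Z/2)^4$.
\end{proof}

\end{document}
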